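\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Qbar}{{\overline{\mathbb{Q}}}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\term}[1]{\textbf{#1}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\frenchspacing
\title{The $p$-adic analytic subgroup theorem with periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

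\begin{abstract}
We define the periods of an arbitrary $p$-adic subspace of the Lie algebra of
a commutative algebraic group. We then prove a sharp lower bound for the
dimension of the subspace in terms of its algebraic vectors, its logarithms of
algebraic points and its periods. The $p$-adic analytic subgroup theorem is the
case of an algebraic subspace and no periods. As an application we extend that
theorem to the transcendental subspaces cut out by the Frobenius of any abelian
variety with good reduction.
\end{abstract}

\maketitle

\section{Introduction}
This paper extends the $p$-adic analytic subgroup theorem to periods, and to a
class of subspaces which are not spanned by algebraic vectors.

Let $G$ be a commutative algebraic group over $\Qbar$ and $V$ an algebraic
subspace of its Lie algebra. The theorem asserts that an algebraic point whose
$p$-adic logarithm lies in the span of $V$ belongs to an algebraic subgroup
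tangent to $V$. It was stated by Bertrand \cite{bertrand} and proved by Matev
\cite{matev} and by Fuchs and Pham \cite{fp}. A quantitative version is given in
\cite{fp2}, and recent applications in \cite{bsw,ms}. Unlike W\"ustholz's
complex theorem \cite{wustholz}, it has no case corresponding to periods,
because the $p$-adic logarithm kills torsion. The same gap appears in
Waldschmidt's algebraic subgroup theorem \cite{wald88,wald11}, which is the
strongest published result known to us for an arbitrary subspace $W$. Over
$\bC$ it improves with the number of periods in $W$, and over $\bC_p$ that term
is missing.

We supply the missing term. If $u$ is a complex period in $W$, then the torsion
points $\exp(u/m)$ stay in a compact piece of the leaf $\exp W$. This property
makes sense in Berkovich's geometry, and we use it as a definition. Suppose
that $W$ contains $V$, the logarithms of $r$ independent algebraic points, and
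$k$ independent periods. In the semistable case we prove
\begin{equation}\label{eq:intro}
  \frac{\dim W-\dim V}{\dim G-\dim V}\ \geq\ \frac{r+k}{r+b},
\end{equation}
where $b$ is the first Betti number of $G$. Equality can occur. The general
statement, which assumes neither semistability nor good reduction, is in
Section~\ref{sec:main}. Taking $W$ to be the span of $V$ and $k=0$ gives
Matev's theorem. For $k=0$ and a product of a linear group and an abelian
variety, \eqref{eq:intro} is Waldschmidt's $p$-adic bound.

In Section~\ref{sec:frob} we show that every endomorphism of the reduction of
an abelian variety $A$ produces periods. The idea that the special fibre should
replace the Betti lattice is due to Andr\'e \cite{andre}, and was developed by
Ancona and Fr\u{a}\c{t}il\u{a} \cite{af}. We deduce that the analytic subgroup
theorem holds for every sum $N$ of Frobenius eigenspaces in the Lie algebra of
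the universal vector extension of $A$. If $\End A=\bZ$, we also show that the
logarithm of an algebraic point with non-torsion image in $A$ can lie in the
span of $V$ and $N$ only when
\[
(\dim V+1)(\dim N+1)>2\dim A .
\]
Matev's theorem gives the case $N=0$.

The proof occupies Sections~\ref{sec:red} to \ref{sec:props}. It uses division
points as in \cite{wustholz}, Laurent's interpolation determinants
\cite{laurent}, and Philippon's zero estimate \cite{philippon}. The division
points form a Galois-stable set, and the periods reduce the number of leaves
needed to cover this set. Hence all conjugates of the determinant are small at
once.

The conjectures in \cite{af} go much further and predict algebraic
independence. We do not prove them. In particular the four exponentials
problem, where \eqref{eq:intro} would be an equality, is not settled here.

\section{Notation and Main Result}\label{sec:main}
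Fix distinct primes $p$ and $\ell$, and an embedding of $\Qbar$ into
$M=\bC_p$. Algebraic points and their logarithms lie in the closure of $\Qbar$,
so nothing would be gained from a larger field. Groups are written additively.
Algebraic groups and their subgroups are defined over $\Qbar$, and $V_M$ stands
for $V\otimes_\Qbar M$.

Let $G$ be a connected commutative algebraic group with Lie algebra $t_G$. Its
logarithm is defined on the group $G(M)^*$ of points having a sequence of
positive multiples that tends to $0$. Let $b(G)$ be the dimension of the
maximal torus plus twice the dimension of the maximal abelian quotient, so that
$\#G[S]=S^{b(G)}$.

Let $G^\an$ be the Berkovich space of $G$ over $M$, and let
$W\subseteq t_{G,M}$ be any $M$-subspace. Consider the open sets
$\Omega\subseteq G^\an$ such that $\Omega(M)\subseteq G(M)^*$ and such that
$x\mapsto\log x\bmod W$ is induced by an analytic map $\Omega\to t_{G,M}/W$.
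These maps glue, since $M$-points are dense. So there is a largest such set,
which we call $\Omega_W$. It contains $0$.

A \term{period group} for $W$ is a subgroup $\Pi\subseteq G[\ell^\infty]$ which
is contained in a compact subset of $\Omega_W$. Its \term{corank} is the number
$k$ such that $\Pi$ is the product of $(\bQ_\ell/\bZ_\ell)^k$ and a finite
group. The trivial group is always a period group.

Let $V\subseteq t_G$ be a $\Qbar$-subspace and $\Gamma\subseteq G(M)^*$ a
finitely generated group of algebraic points. For a connected algebraic
subgroup $B$ put
\[
\delta(B):=\dim(V+t_B)-\dim V,\qquad \rho(B):=b(B)+\rank(\Gamma\cap B).
\]
We call $(G,V,\Gamma)$ \term{semistable} if $\delta(G)>0$ and, for all such $B$,
\begin{equation}\label{eq:ss}
  \rho(B)\leq\mu\,\delta(B),\qquad\text{where }\mu:=\rho(G)/\delta(G).
\end{equation}

\begin{thm}\label{thm:main}
For any $G$, $V$, $\Gamma$ as above there is a chain
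$B_0\subset\dots\subset B_s=G$ of connected algebraic subgroups, with
$t_{B_0}\subseteq V$ and $\delta_i:=\delta(B_i)-\delta(B_{i-1})>0$, which has
the following property. If $W\subseteq t_{G,M}$ is an $M$-subspace containing
$V$ and $\log\Gamma$, and $\Pi$ is a period group for $W$, then
\[
\dim W-\dim V\ \geq\ \sum_{i=1}^s\delta_i\,\frac{r_i+k_i}{r_i+b_i}.
\]
Here $b_i=b(B_i/B_{i-1})$, the numbers $r_i$ and $k_i$ are the rank and corank
of the images of $\Gamma\cap B_i$ and $\Pi\cap B_i$ in $B_i/B_{i-1}$, and
$0/0$ is read as $0$. If $(G,V,\Gamma)$ is semistable, one may take the chain
$0\subset G$.
\end{thm}

\begin{cor}\label{cor:ast}
Let $\gamma\in G(M)^*$ be algebraic with $\log\gamma\in V_M$, and let $\Pi$ be
a period group for $V_M$. Then some algebraic subgroup $B$ with
$t_B\subseteq V$ contains both $\gamma$ and $\Pi$.
\end{cor}
\begin{proof}
Take $\Gamma=\bZ\gamma$ and $W=V_M$. Since $k_i\leq b_i$, all $r_i$ and $k_i$
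vanish. So $\gamma$ and $\Pi$ generate a finite subgroup of $G/B_0$. Let $B$ be
its preimage.
\end{proof}

\begin{rem}
For $\Pi=0$ this is \cite[Theorem 1]{matev}. A disconnected $G$ is handled by
passing to a multiple of $\gamma$.
\end{rem}

The next lemma is our means of finding and transporting period groups.

\begin{lemma}\label{lem:funct}
\textup{(a)} Let $X$ be an open subset of the Berkovich space of a smooth
$M$-variety, and $u:X\to G^\an$ a morphism with $u(X(M))\subseteq G(M)^*$. If
$\log u(x)\bmod W$ is induced by an analytic map on $X$, then
$u(X)\subseteq\Omega_W$.

\textup{(b)} Let $\Pi$ be a period group for $W$. If $f:G\to G'$ is a
homomorphism and $df(W)\subseteq W'$, then $f(\Pi)$ is a period group for $W'$.
If $B\subseteq G$ is a connected subgroup, then $\Pi\cap B$ is a period group
for $W\cap t_{B,M}$.
\end{lemma}
\begin{proof}
(a) Let $U\subset G^\an$ be an open polydisc around $0$ on which $\log$ is
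analytic. The map $X\times U\to G^\an$, $(x,y)\mapsto u(x)+y$, is smooth,
because it is an open immersion into $X\times G^\an$ followed by a projection.
A smooth map has open image $\Omega$, and has sections \'etale locally on
$\Omega$ \cite[\S6.2]{ducros}. Every $M$-point of $\Omega$ lifts, so
$\Omega(M)\subseteq G(M)^*$. Compose the analytic map
$\log u(x)+\log y\bmod W$ with the local sections. The resulting maps induce
$\log\bmod W$ on $M$-points, so they agree on overlaps. Analytic functions form
an \'etale sheaf \cite[\S4.1]{berk93}, hence these maps descend to $\Omega$.

(b) By (a) we have $f(\Omega_W)\subseteq\Omega_{W'}$. The set
$\Omega_W\cap B^\an$ lies in the corresponding open subset of $B^\an$, and
$B^\an$ is closed in $G^\an$. In both cases compact sets go to compact sets.
\end{proof}

\section{Logarithms and Frobenius}\label{sec:frob}
Let $A/\Qbar$ be an abelian variety of dimension $g\geq1$ with good reduction
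$\bar A$ over $\Fbar$. Let $E$ be its universal vector extension and $H:=t_E$
its de Rham homology. Then $\dim H=b(E)=2g$ and $E(M)^*=E(M)$.

The semisimple algebra $R:=\End(\bar A)\otimes\Qbar$ acts on $H_M$ through the
crystalline comparison, extending the action of $\End A$. An element
$\varphi\in\End\bar A$ has integral trace and has rank $2\dim\varphi(\bar A)$.
We call a subspace of $H_M$ \term{crystalline} if it equals $e(H_M)$ for an
idempotent $e\in R$. Every sum of Frobenius eigenspaces is crystalline. Examples
are the slope subspaces.

\begin{lemma}\label{lem:cris}
For $\varphi\in\End\bar A$, the subspace $N=\varphi(H_M)$ has a period group
of corank $\dim N$.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be an abelian scheme extending $A$ over the ring of integers
$\cO$ of a large finite extension of $\bQ_p$, and let $\mathcal E$ be its
universal vector extension. By Drinfeld's rigidity lemma
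\cite[Lemma 1.1.3]{katz}, some $p^a\varphi$ lifts to
$\mathcal A\otimes\cO/p^2$. The universal extension is a crystal for nilpotent
divided power thickenings \cite[Chapter II]{mm}. So this lift induces an
endomorphism $f$ of the $p$-adic completion of $\mathcal E$. It lies over
$p^a\varphi$ on the special fibre, and its differential is the action of
$p^a\varphi$ on $H_M$.

The generic fibre $E_0\subset E^\an$ of the completion is compact. It contains
$E[\ell^\infty]$, since $\mathcal E[\ell^m]$ is finite \'etale. It is a bundle
of closed unit polydiscs over $A^\an$. Let $X\supset E_0$ be the corresponding
bundle of open polydiscs of radius $\abs{p}^{-1}$. Then $X$ is open in $E^\an$
and $pX\subseteq E_0$. Hence $u(x):=f(px)$ is an analytic homomorphism on $X$,
and
\[
\log u(x)=p^{a+1}\varphi(\log x)\in N .
\]
By Lemma~\ref{lem:funct}(a), $u(E_0)$ is a compact subset of $\Omega_N$. It
contains $\Pi:=u(E[\ell^\infty])$. Reduction identifies $\Pi$ with
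$\varphi(\bar A[\ell^\infty])$, whose corank is $2\dim\varphi(\bar A)=\dim N$.
\end{proof}

To handle algebraic coefficients, let $F\subset\Qbar$ be a number field of
degree $q$. Put $A_F=A\otimes_\bZ\cO_F$ and $E_F=E\otimes_\bZ\cO_F$. The Lie
algebra of a group with an action of $\cO_F$ is the sum of eigenspaces
$t^\sigma$ indexed by the embeddings $\sigma:F\to\Qbar$. We write $t^1$ for the
one belonging to the inclusion, and $t'$ for the sum of the others. For $E_F$
each $t^\sigma$ is a copy of $H$. We need three facts.

\begin{lemma}\label{lem:coeff}
\textup{(a)} If $e\in\End(\bar A)\otimes F$ is an idempotent and $N=e(H_M)$,
then $N\oplus t'_M$ has a period group of corank $q\dim N$ in $E_F$.

\textup{(b)} Let $B$ be a connected $\cO_F$-stable subgroup of
$E_F\times(\Ga\otimes\cO_F)^r$. There is an idempotent
$\psi_B\in\End(A)\otimes F$ with $\psi_B(H)\oplus0\subseteq t_B^1$ and
$b(B)=q\dim\psi_B(H)$.

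\textup{(c)} If $\cO_F$ acts on $G$ and preserves $V$ and $\Gamma$, then it
suffices to check \eqref{eq:ss} for $\cO_F$-stable $B$.
\end{lemma}
\begin{proof}
(a) The trace of $e$ lies in $F$, and its image under $\sigma$ is the rank of
$e$ on $t^\sigma_M$. So all these ranks equal $\dim N$. Apply
Lemma~\ref{lem:cris} to $A_F$ and an integral multiple of $e$, and then enlarge
the subspace.

(b) By Poincar\'e reducibility, the image $A'$ of $B$ in $A_F$ is cut out by an
idempotent $\psi_B$. As in (a), $2\dim A'=q\dim\psi_B(H)$. Now $B$ is a vector
extension of $A'$, so the universal extension of $A'$ maps to $B$. The
universal extension has no non-zero homomorphism to $\Ga$, so this map is the
natural one into $E_F\times0$.

(c) The function $\Psi=\rho-\mu\delta$ takes finitely many values and satisfies
\[
\Psi(B+B')+\Psi((B\cap B')^0)\geq\Psi(B)+\Psi(B').
\]
So there is a largest $B$ at which $\Psi$ is maximal. For $0\neq a\in\cO_F$ we
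have $\Psi(aB)\geq\Psi(B)$, hence $aB\subseteq B$.
\end{proof}

\begin{thm}\label{thm:cris}
Let $N\subseteq H_M$ be crystalline, and let $x\in N$ lie in the $\Qbar$-span
of $H$ and $\log E(\Qbar)$. Then $x\in\psi(H_M)\subseteq N$ for some idempotent
$\psi\in\End(A)\otimes\Qbar$.
\end{thm}
\begin{proof}
We may assume $x\neq0$. Choose an idempotent $\psi\in\End(A)\otimes\Qbar$ of
least rank $m$ with $x\in\psi(H_M)$. Write $N=e_0(H_M)$. Since $R$ is
semisimple, $R(1-e_0)+R(1-\psi)=R(1-e)$ for an idempotent $e$. Then $\psi e=e$
and $e(H_M)=N\cap\psi(H_M)$. Let $\nu$ be the rank of $e$. We have to show that
$\nu\geq m$.

Write $x=h+\sum\beta_i\log\gamma_i$ with $h\in H$, and let $F$ contain the
$\beta_i$ and the coefficients of $\psi$ and $e$. Let $E'\subseteq E_F$ be the
image of an integral multiple $a\psi$. Apply $a\psi$ to $h$ and to
$\sum\gamma_i\otimes\beta_i$, after clearing denominators. Replacing $x$ by a
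multiple, we may thus assume that $h\in\psi(H)$ and that $x-h$ is the
$t^1$-component of $\log\gamma$ for some $\gamma\in E'(\Qbar)$. Put
\begin{gather*}
G=E'\times(\Ga\otimes\cO_F),\qquad \Gamma=\cO_F\cdot(\gamma,1),\\
V=\Qbar\cdot(-h,1)\oplus t_G',\qquad W=V_M+(e(H_M)\oplus0).
\end{gather*}
Then $\log\Gamma\subset W$, $\dim W-\dim V=\nu$, $\delta(G)=m$, $b(G)=qm$ and
$\rank\Gamma=q$. The period group constructed in Lemma~\ref{lem:coeff}(a)
reduces into the image of $e$. As $\psi e=e$, its image under $a\psi$ is a
period group for $W$ of corank $q\nu$.

We check semistability. Let $B$ be connected and $\cO_F$-stable, and put
$m'=\dim\psi_B(H)$. Lemma~\ref{lem:coeff}(b) gives $\delta(B)\geq m'$ and
$b(B)=qm'$. The rank of $\Gamma\cap B$ is $0$ or $q$. So
$\rho(B)\leq q\delta(B)\leq\mu\delta(B)$, unless this rank is $q$ and
$\delta(B)=m'$. In that case $t_B^1\subseteq(\psi_B(H)\oplus0)+\Qbar\cdot(-h,1)$
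and $(x-h,1)\in t^1_{B,M}$. Hence $x\in\psi_B(H_M)$, so $m'\geq m$ and
$\delta(B)=\delta(G)$. Then \eqref{eq:ss} holds trivially.

Theorem~\ref{thm:main} now gives $\nu/m\geq(1+\nu)/(1+m)$, that is,
$\nu\geq m$.
\end{proof}

\begin{cor}\label{cor:cris}
Let $f:G\to E$ be a homomorphism, $V\subseteq t_G$ a $\Qbar$-subspace,
$N\subseteq H_M$ a crystalline subspace, and $W=V_M\cap(df)^{-1}(N)$. If
$\gamma\in G(M)^*$ is algebraic and $\log\gamma\in W$, then $\gamma$ lies in an
algebraic subgroup $B$ with $t_B\subseteq W$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:cris} to $\log f(\gamma)$, and then
Corollary~\ref{cor:ast} to the algebraic subspace $V\cap(df)^{-1}(\psi(H))$.
\end{proof}

\begin{rem}
If $\End A=\bZ$, Theorem~\ref{thm:cris} shows that a proper crystalline
subspace contains no non-zero algebraic vector. Such subspaces therefore lie
outside the scope of \cite{matev}. It also shows that the logarithm of a
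non-torsion point of $E(\Qbar)$ has a non-zero component in every Frobenius
eigenspace. For components under a field of endomorphisms of $A$ itself, see
\cite{bsw}.
\end{rem}

\begin{thm}\label{thm:generic}
Assume $\End A=\bZ$. Let $V\subseteq H$ be a $\Qbar$-subspace of dimension $d$,
and $N\subseteq H_M$ a crystalline subspace of dimension $\nu$. Let
$\gamma_1,\dots,\gamma_r\in E(\Qbar)$ have linearly independent images in $A$.
Then the $M$-span $W$ of $V$, $N$ and the $\log\gamma_i$ satisfies
\[
\dim W-d\ \geq\ (2g-d)\,\frac{r+\nu}{r+2g}.
\]
\end{thm}
\begin{proof}
We may assume $d<2g$. Choose $F$ as in Lemma~\ref{lem:coeff}(a). In $G=E_F$
consider $\Gamma=\sum\gamma_i\otimes\cO_F$ and the subspaces $V\oplus t'$ and
$W\oplus t'_M$. For a connected $\cO_F$-stable $B$, the idempotent $\psi_B$ is
$0$ or $1$. If it is $0$, then $B$ is a vector group and $\rho(B)=0$. If it is
$1$, then $\delta(B)=\delta(G)$. So the triple is semistable, and
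Theorem~\ref{thm:main} applies with rank $qr$, corank $q\nu$ and $b(G)=2gq$.
\end{proof}

If $r=1$ and $\log\gamma_1\in V_M+N$, then $\dim W-d\leq\nu$. The theorem then
gives $(d+1)(\nu+1)>2g$, as stated in the introduction.

Next take for $V$ the kernel of $H\to t_A$. Suppose that the image $U$ of $N$
in $t_{A,M}$ has dimension $j<g$. Since $\nu\geq j$, the points of $A(\Qbar)$
with logarithm in $U$ form a group of rank at most
\[
\frac{g(2j-\nu)}{g-j}\ \leq\ \frac{gj}{g-j}.
\]
The bound given by \cite{wald11} is $2gj/(g-j)$.

\begin{rem}
Inequality \eqref{eq:intro} is sharp. For any $A$, let $G=E\times\Ga^r$ and
$V=0$. Let $\Gamma$ be generated by $r$ algebraic points lying over the
standard basis of $\Ga^r$. Lemma~\ref{lem:coeff}(b) with $F=\bQ$ gives
$\rho(B)\leq\dim B$, so the triple is semistable. Let $W$ be spanned by
$\log\Gamma$ and a subspace $N$ as in Lemma~\ref{lem:cris}. Then both sides of
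\eqref{eq:intro} equal $(r+\dim N)/(r+2g)$.
\end{rem}

\section{Reduction to the semistable case}\label{sec:red}
From now on we write $n=\dim G$, $d=\dim V$, $w=\dim W$, $b=b(G)$ and
$r=\rank\Gamma$. The last sentence of Theorem~\ref{thm:main} reads as follows.

\begin{thm}\label{thm:ss}
Let $(G,V,\Gamma)$ be semistable. If $W$ contains $V$ and $\log\Gamma$ and has
a period group $\Pi$ of corank $k$, then $(r+b)(w-d)\geq(r+k)(n-d)$.
\end{thm}

\begin{lemma}
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:ss}.
\end{lemma}
\begin{proof}
We use induction on $n$. If $V=t_G$, take $s=0$. Otherwise, among the connected
subgroups $B$ with $\delta(B)<\delta(G)$, choose one which minimizes
\[
\frac{\rho(G)-\rho(B)}{\delta(G)-\delta(B)}.
\]
Denote images in $G'=G/B$ by a prime. For a connected subgroup $C\supseteq B$,
the invariants of $C/B$ with respect to $(V',\Gamma')$ are
$\delta(C)-\delta(B)$ and $\rho(C)-\rho(B)$. So $(G',V',\Gamma')$ is
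semistable. By Lemma~\ref{lem:funct}(b), $\Pi'$ is a period group for $W'$, and
$\Pi\cap B$ is one for $W\cap t_{B,M}$. We have
\[
w-d=\bigl(\dim W'-\dim V'\bigr)+\bigl(\dim(W\cap t_{B,M})-\dim(V\cap t_B)\bigr).
\]
Bound the first bracket by Theorem~\ref{thm:ss}, and the second by the
induction hypothesis for $(B,V\cap t_B,\Gamma\cap B)$. The required chain is
the chain of $B$ followed by $G$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}
Suppose that Theorem~\ref{thm:ss} fails. Since $k\leq b$, this means that $w<n$
and $(b-k)(n-d)<(r+b)(n-w)$. We can therefore fix a real number $\theta$ with
\begin{equation}\label{eq:theta}
  0\leq\frac{b-k}{n-w}<\theta<\frac{r+b}{n-d}=\mu .
\end{equation}
Let $S$ be a large power of $\ell$. The letter $c$ stands for various positive
constants independent of $S$.

We use Serre's compactification $\bar G$ of $G$ \cite[\S1]{serre}. It maps to
the maximal abelian quotient of $G$, and addition extends to an action
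$G\times\bar G\to\bar G$. The boundary divisor $Z=\bar G\setminus G$ is
invariant under translations. Multiplication by $\ell$ extends to $\bar G$, and
$[\ell]^*Z-Z$ is effective with support in $Z$. The sum of $Z$ and the pullback
of a suitable symmetric ample divisor is very ample. We use this divisor to
embed $\bar G$ in a projective space with coordinates $X_0,\dots,X_N$, and we
let $h$ be the absolute logarithmic height.

Let $\cY\subseteq\Omega_W$ be the zero locus of the analytic map
$\log\bmod W$. On invariant vector fields the differential of this map is the
projection $t_{G,M}\to t_{G,M}/W$. So $\cY$ is smooth of dimension $w$ and has
no boundary, and the invariant vector fields in $W$ are tangent to it.

Let $G_0\subset G^\an$ be a small subgroup which $\log$ maps isomorphically
onto a closed polydisc. The group $G_0(M)$ is $\ell$-divisible.

\begin{lemma}\label{lem:cover}
If $G_0$ is small enough, there are a number $0<\varepsilon<1$ and finitely
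many strictly affinoid domains $Y\subseteq\cY$ with the following properties.
Each $Y$ lies in a chart $X_i\neq0$ and comes with a surjection
$M\langle z_1,\dots,z_m\rangle\to\cO(Y)$. Every point of $\Pi+G_0(M)$ whose
logarithm is in $W$ lies in some $Y$ and satisfies
$\max_i\abs{z_i}\leq\varepsilon$ there.
\end{lemma}
\begin{proof}
Let $C\subset\Omega_W$ be a compact set containing $\Pi$. The points of
$(G\times G)^\an$ lying over $C\times G_0$ form a compact set, which decreases
to $C\times\{0\}$ as $G_0$ shrinks. So for small $G_0$ its image $C'$ under
addition is contained in $\Omega_W$.

Each $y\in C'\cap\cY$ has a strictly affinoid neighbourhood $Y$ in $\cY$ which
is contained in a chart. As $\cY$ has no boundary, $y$ is an interior point of
$Y$, and so its reduction is a closed point \cite[\S2.5]{berk90}. Subtracting
constants from affinoid generators $z_i$ of $\cO(Y)$, we obtain
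$\abs{z_i(y)}<1$ for all $i$. The lemma follows by compactness of $C'\cap\cY$.
\end{proof}

Let $\cO_M$ be the valuation ring of $M$. For each $Y$, let $R_Y$ be the image
of $\cO_M\langle z_1,\dots,z_m\rangle$ in $\cO(Y)$, and let $I_Y$ be the ideal
of $R_Y$ generated by the $z_i$.

\begin{lemma}\label{lem:count}
For $J\geq1$, the $\cO_M$-module $R_Y/I_Y^J$ is generated by at most $cJ^w$
elements.
\end{lemma}
\begin{proof}
The module is finitely generated. By Nakayama's lemma it suffices to bound the
dimension of $(R_Y/I_Y^J)\otimes\Fbar$. The ring $R_Y\otimes\Fbar$ is the
special fibre of a flat model of $Y$, so it is a finitely generated algebra of
Krull dimension $w$. The number in question is either zero or the value at $J$
of its Hilbert--Samuel function at the point $z=0$.
\end{proof}

Replacing $\Gamma$ by a subgroup of finite index changes no ranks. So we may
assume that $\Gamma$ has a basis $\gamma_1,\dots,\gamma_r$ in $G_0(M)$. For
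$j\geq1$ put
\[
\Sigma_j:=\Bigl\{x\in G(\Qbar)\colon Sx=\sum_i s_i\gamma_i
\text{ for some integers }0\leq s_i\leq jS\Bigr\}.
\]

\begin{lemma}\label{lem:height}
Every $x\in\Sigma_n$ satisfies $h(x)\leq c\log S$.
\end{lemma}
\begin{proof}
We have $h=\hat h+h_Z+O(1)$, where $\hat h$ is the pullback of a N\'eron--Tate
height and $h_Z$ is a height attached to $Z$. First,
$\hat h(x)=S^{-2}\hat h(Sx)\leq c$. Next, on $G(\Qbar)$ we have
$h_Z(y)\leq h_Z(\ell y)+c$, and a fixed translation changes $h_Z$ by a bounded
amount. Write $S=\ell^m$ and put
\[
x_j=\ell^jx-\sum_i\floor{\ell^js_i/S}\gamma_i\qquad(0\leq j\leq m).
\]
The points $x-x_0$ and $\ell x_j-x_{j+1}$ belong to a finite set independent of
$S$. Hence $h_Z(x)\leq h_Z(x_0)+c$ and $h_Z(x_j)\leq h_Z(x_{j+1})+c$. Since
$x_m=0$, we get $h_Z(x)\leq cm$.
\end{proof}

\section{Differentiation}
Let $\Delta_1,\dots,\Delta_d$ be a basis of $V$, viewed as invariant vector
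fields. For $t\in\bZ_{\geq0}^d$ write
$\Delta^t=\Delta_1^{t_1}\cdots\Delta_d^{t_d}$ and $\abs{t}=t_1+\dots+t_d$. Let
$K$ be a number field over which $G$, its embedding, the $\Delta_j$ and the
$\gamma_i$ are defined.

\begin{lemma}\label{lem:diff}
There is an integer $a\geq1$ with the following property. If $P$ is a monomial
of degree $D\geq1$, then $a^{\abs t}\Delta^t(P/X_i^D)$ is a polynomial of degree
at most $D+c\abs t$ in the $X_l/X_i$, with coefficients in $\cO_K$. At each
archimedean place, the sum of the absolute values of its coefficients is at
most $(c(D+\abs t))^{\abs t}$.
\end{lemma}
\begin{proof}
Since $G$ acts on $\bar G$, the $\Delta_j$ are regular on $\bar G$. So each
$\Delta_j(X_l/X_i)$ is a polynomial in the affine coordinates. Let $a$ be a
common denominator of these polynomials, and use Leibniz' rule and induction
on $\abs t$.
\end{proof}

We need the following case of Philippon's zero estimate
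\cite[Th\'eor\`eme 2.1]{philippon}. Its proof is algebraic, and gives a
subgroup over $\Qbar$ when the data are defined over $\Qbar$.

\begin{thm}\label{thm:zero}
There is a constant $c_0\geq1$, depending only on $G$ and its embedding, such
that the following holds. Let $\Sigma\subset G(\Qbar)$ be a finite set
containing $0$, and let $D,T\geq1$. Let $P$ be a form of degree $D$ over $\Qbar$
which is not identically zero on $G$. Suppose that $P$ vanishes to order greater
than $nT$ along $V$ at all sums of $n$ points of $\Sigma$. Then there is a
connected algebraic subgroup $B\neq G$ with
\[
T^{\dim((V+t_B)/t_B)}\cdot\#\bigl((\Sigma+B)/B\bigr)\leq c_0D^{\dim(G/B)}.
\]
\end{thm}

\section{Proof of Theorem~\ref{thm:ss}}
Fix an integer $c_1>c_0$ and put
\[
D=\floor{S^\theta},\qquad T=c_1D,\qquad J=\floor{D(\log D)^2}.
\]
Choose monomials $P_1,\dots,P_L$ of degree $D$ which form a basis of the forms
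of degree $D$ modulo the ideal of $\bar G$. Then $D^n/c\leq L\leq cD^n$.

For $x\in G(\Qbar)$ let $i(x)$ be the least index with $X_{i(x)}(x)\neq0$, and
put $\norm x=\max_l\abs{(X_l/X_{i(x)})(x)}\geq1$, using the absolute value of
$M$. Let $\mathcal M$ be the matrix with entries
\[
\Delta^t\bigl(P_j/X_{i(x)}^D\bigr)(x).
\]
Its columns are indexed by $1\leq j\leq L$, and its rows by the pairs $(x,t)$
with $x\in\Sigma_n$ and $\abs t\leq nT$. The three propositions below hold for
all large $S$, and are proved in Section~\ref{sec:props}.

\begin{prop}[Auxiliary determinant]\label{prop:aux}
The matrix $\mathcal M$ has a non-zero $L\times L$ minor.
\end{prop}

\begin{prop}[Upper bound]\label{prop:upper}
If $\Lambda$ is the minor of $\mathcal M$ with rows
$(x_1,t_1),\dots,(x_L,t_L)$, then
\[
\log\abs\Lambda\leq-\frac{LJ}{c}+cD\sum_{i=1}^L\bigl(1+\log\norm{x_i}\bigr).
\]
\end{prop}

\begin{prop}[Lower bound]\label{prop:lower}
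If $\Lambda$ is a non-zero $L\times L$ minor of $\mathcal M$, then the mean of
$\log\abs{\sigma\Lambda}$ over $\sigma\in\mathrm{Gal}(\Qbar/K)$ is at least
$-cLD\log D$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:ss}]
Let $\Lambda$ be a non-zero minor, with rows $(x_i,t_i)$. The set $\Sigma_n$ is
stable under $\mathrm{Gal}(\Qbar/K)$. So $\sigma\Lambda$ is the minor of
$\mathcal M$ with rows $(\sigma x_i,t_i)$, and Proposition~\ref{prop:upper}
applies to it. The mean of $\log\norm{\sigma x_i}$ is at most $[K:\bQ]h(x_i)$,
which is at most $c\log D$ by Lemma~\ref{lem:height}. Averaging over $\sigma$
and comparing with Proposition~\ref{prop:lower}, we obtain $J\leq cD\log D$.
This is false for large $S$.
\end{proof}

\section{Proofs of the main propositions}\label{sec:props}
\subsection{The auxiliary determinant}
\begin{proof}[Proof of Proposition~\ref{prop:aux}]
Suppose that the columns of $\mathcal M$ are linearly dependent. Then
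Theorem~\ref{thm:zero} applies with $\Sigma=\Sigma_1$ and gives a subgroup
$B\neq G$. Put
\[
n'=\dim(G/B),\qquad\delta'=\delta(G)-\delta(B),\qquad\rho'=\rho(G)-\rho(B).
\]
The image of $V$ in $t_{G/B}$ has dimension $n'-\delta'$. As $B$ is divisible,
the image of $\Sigma_1$ in $G/B$ consists of all $S$-division points of the
images of the points $\sum s_i\gamma_i$ with $0\leq s_i\leq S$. It therefore has
at least $S^{\rho'}$ elements. Semistability gives $\rho'\geq\mu\delta'$. Hence
\[
c_1^{\,n'-\delta'}S^{\mu\delta'}\leq c_0D^{\delta'}\leq c_0S^{\theta\delta'}.
\]
If $\delta'>0$, this fails for large $S$ by \eqref{eq:theta}. If $\delta'=0$, it
fails because $n'\geq1$ and $c_1>c_0$.
\end{proof}

\subsection{The upper bound}
We shall show that $\mathcal M$ is $p$-adically very close to a matrix of rank
at most $L/2$.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $\mathcal T$ be a set of representatives of $G[S]$ modulo $\Pi\cap G[S]$.
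Then $\#\mathcal T\leq S^{b-k}$. For $x\in\Sigma_n$ there is $y_0\in G_0(M)$
with $Sy_0=Sx$, and $\log y_0\in W$. Since $x-y_0\in G[S]$, we can write
\[
x=y+\tau,\qquad\tau\in\mathcal T,\quad y\in\Pi+G_0(M),\quad\log y\in W.
\]
By Lemma~\ref{lem:cover}, $y$ lies in one of the domains $Y$ and satisfies
$\abs{z_i(y)}\leq\varepsilon$.

The action $G\times\bar G\to\bar G$ is given by finitely many tuples
$\Phi=(\Phi_0,\dots,\Phi_N)$ of bihomogeneous polynomials, which together have
no common zero on $G\times\bar G$. In the first argument substitute the affine
coordinates of the chart containing $Y$. In the second substitute coordinates of
$\tau$ whose largest absolute value is $1$. After multiplying the $\Phi$ by a
fixed constant, we have $\Phi_l(\c,\tau)\in R_Y$ for all $\Phi$, $l$, $Y$
and $\tau$. As $Y\times\bar G^\an$ is compact, we can choose $\Phi$ for each
$x$ so that $\max_l\abs{\Phi_l(y,\tau)}\geq1/c$.

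In this way each row of $\mathcal M$ receives a label $(\tau,Y,\Phi)$, and there
are at most $cS^{b-k}$ labels. For the row $(x,t)$ put
\[
f_j=P_j(\Phi(\,\cdot\,,\tau))\in R_Y,\qquad u=\Phi_{i(x)}(\,\cdot\,,\tau)\in R_Y .
\]
Then $f_j$ depends only on $j$ and the label, and
$\abs{u(y)}\geq1/(c\norm x)$. The $\Delta_i$ are invariant and tangent to $\cY$.
So the entries of the row are $\lambda(f_1),\dots,\lambda(f_L)$, where
$\lambda$ is the linear form
\[
\lambda(f):=\Delta^t(fu^{-D})(y).
\]

Fix a non-zero $a\in\cO_M$ with $a\Delta_i(R_Y)\subseteq R_Y$ for all $i$ and
$Y$. By induction on $\abs t$,
\[
a^{\abs t}\Delta^t(fu^{-D})=f^*u^{-D-\abs t},
\]
where $f^*\in R_Y$ if $f\in R_Y$, and $f^*\in I_Y^{J-\abs t}$ if $f\in I_Y^J$.
Since $\abs t\leq nc_1D$, this gives
\begin{equation}\label{eq:row}
\abs{\lambda(f)}\leq(c\norm x)^{cD}\ \text{ on }R_Y,\qquad
\abs{\lambda(f)}\leq\varepsilon^J(c\norm x)^{cD}\ \text{ on }I_Y^J .
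\end{equation}

By Lemma~\ref{lem:count}, for each label we can write $f_j=f_j'+f_j''$, where
$f_j''\in I_Y^J$ and the $f_j'\in R_Y$ span an $M$-space of dimension at most
$cJ^w$. Correspondingly $\mathcal M=\mathcal M'+\mathcal M''$, and
\[
\rank\mathcal M'\leq cS^{b-k}J^w\leq cS^{b-k}D^w(\log D)^{2w}\leq L/2
\]
for large $S$, because $b-k<\theta(n-w)$.

Expand $\Lambda$ by multilinearity in the rows. A term which takes more than
$L/2$ rows from $\mathcal M'$ vanishes. Every other term takes at least $L/2$
rows from $\mathcal M''$. By \eqref{eq:row} and the ultrametric inequality,
\[
\abs\Lambda\leq\varepsilon^{JL/2}\prod_{i=1}^L(c\norm{x_i})^{cD}.\qedhere
\]
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Proposition~\ref{prop:lower}]
At each place, bound $\Lambda$ by the product of the largest entries of its
rows, with an extra factor $L!$ at the archimedean places. Lemmas
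\ref{lem:diff} and \ref{lem:height} then give
\[
h(\Lambda)\leq\log L!+\sum_{i=1}^L\bigl(cD\log D+cD\,h(x_i)\bigr)\leq cLD\log D .
\]
The mean of $\max(0,\log\abs{\sigma\Lambda^{-1}})$ is at most
$[K:\bQ]\,h(\Lambda^{-1})$. By the product formula
$h(\Lambda^{-1})=h(\Lambda)$, and the proposition follows.
\end{proof}

\end{document}
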